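# The moduli space of stable curves of genus at least four is not a Mori dream space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge4$ and in every characteristic, we exhibit big divisors on $\overline M_g$ whose section rings are not finitely generated. Over $\mathbb C$, the space $\overline M_g$ is a Mori dream space exactly when $g\le3$. Using the recent proof of Nagata's conjecture, we also show that the movable cone of $\overline M_g$ is not rational polyhedral when $g\ge11$ and $g-1$ is not a square.

## 1. Introduction

A normal $\mathbb Q$-factorial projective variety with finitely generated class group is a *Mori dream space* if its Cox ring is finitely generated [HK]. On such a variety every divisor has a finitely generated section ring, and the movable cone is rational polyhedral.

**Previous results.** Over $\mathbb C$, the space $\overline M_{g,n}$ is known not to be a Mori dream space in the following cases:

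- $g\ge3$, $n\ge1$, by Keel [Ke], who showed that $\psi$-classes are nef but not semiample;
- $g\ge2$, $n\ge2$, where Mullane [Mu] showed that the pseudoeffective cone is not polyhedral;
- $g=1$, $n\ge3$, by Chen and Coskun [CC];
- $g=0$, $n\ge7$, by Braun [Br], completing a line of work begun by Castravet and Tevelev [CT].

Choi [Ch] extended Keel's argument to large faces of the nef cone of $\overline M_{g,n}$. All these results need a marked point. The Mori dream property passes to images [Ok], so its failure on $\overline M_{g,n}$ says nothing about $\overline M_g$. The unpointed spaces are the only infinite family left, and to my knowledge the question was open for every $g\ge4$.

**New results.** Let $\lambda,\delta_0,\dots,\delta_{\lfloor g/2\rfloor}$ be the Hodge and boundary classes.

**Theorem A.** *Let $g\ge4$, over an algebraically closed field $k$ of any characteristic. Let $B=\sum b_i\delta_i$ have rational coefficients $b_i\ge0$, with $b_1=0$ and $b_i>0$ for some $i\ge2$. For every sufficiently large rational $a$, the section ring of the big divisor $a\lambda-B$ is not finitely generated. In particular, $\overline M_g$ is not a Mori dream space.*

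The simplest example is $a\lambda-\delta_2$.

**Theorem B.** *Let $k=\mathbb C$ and $g\ge11$. The image of the movable cone of $\overline M_g$ under $a\lambda-\sum b_i\delta_i\mapsto(b_i)$ has closure*
$$\{\,b_i\ge0\text{ for all }i,\quad b_1\le2\sqrt{g-1}\;b_0\,\}.$$
*Hence the closed movable cone is not rational polyhedral if $g-1$ is not a square.*

Theorem B uses Nagata's conjecture, proved in the preprint [OA]. Nothing else in this paper depends on it.

The bound in Theorem A is sharp. The space $\overline M_2=\overline M_{0,6}/S_6$ is a Mori dream space by [HK, Ok]. In Section 5 we deduce from work of Rulla [Ru] and Hyeon–Lee [HL] that $\overline M_3$ is one too. That section is included for completeness, without a claim of novelty.

**Corollary C.** *Over $\mathbb C$, and for $g\ge 2$, the space $\overline M_g$ is a Mori dream space if and only if $g\le3$.*

**Method.** We start from Choi's idea [Ch]: pull a divisor back along a clutching map to Keel's surface $C\times C$, and exploit an asymmetry between the coefficients of $\psi_1$ and $\psi_2$. As in [Ch], we build positive divisors from $\kappa$ and boundary classes, and test them on boundary strata.

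Choi's asymmetry comes from a marked point. We obtain it instead from a valuation that weights two nodes unequally. The obstruction on $C\times C$ is then numerical: the effective cone is round at the class of a fibre, a phenomenon used in [Vo, Ra, Mu]. The main new step is to transfer this to sections on all of $\overline M_g$. We do so by localizing at a fibre of the Torelli map, where the boundary branches of the two nodes become separate divisors.

## 2. Preliminaries

Write $\mathcal X=\overline{\mathcal M}_g$ for the stack, $X=\overline M_g$ for its coarse space, and $\Delta_i$ for the boundary divisors. A sufficiently divisible power of a line bundle on $\mathcal X$ descends to $X$, with the same sections. The section ring of a $\mathbb Q$-divisor $L$ is $\bigoplus H^0(X,mL)$, where $m$ runs over the nonnegative multiples of a sufficiently divisible integer. Its finite generation does not depend on that integer.

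We use two standard facts, valid in all characteristics.

1. The class $\kappa=12\lambda-\sum\delta_i$ is ample [Co].
2. The Torelli map extends to a morphism from $X$ to the Satake compactification of $A_g$. It sends a stable curve to the principally polarized Jacobian of its normalization, and $\lambda$ is the pullback of an ample class [FC, Ch. V].

Let $f:X\to Y$ be the Stein factorization of this morphism. It is birational, and $\lambda$ is the pullback of an ample class on $Y$, also written $\lambda$. By Torelli's theorem and unique decomposition of principally polarized abelian varieties, two stable curves have the same Satake image exactly when their normalizations have the same components of positive genus.

Let $C$ be a smooth projective curve of genus $\gamma\ge1$. On $C\times C$, let $\Delta$ be the diagonal and $K_1,K_2$ the two pullbacks of $K_C$. This surface carries the family of stable curves $(C,p_1,p_2)$. Over $\Delta$ the two points lie on a rational tail, and the smoothing parameter of its node vanishes simply along $\Delta$. The cotangent classes are $\psi_i=K_i+\Delta$. Put
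$$M(i,j;m)=i\psi_1+j\psi_2-m\Delta=iK_1+jK_2+(i+j-m)\Delta .$$

**Lemma 1.**

(a) *If $i,j\ge0$ and $0\le m\le i+j$, then $M(i,j;m)$ is nef.*

*Now suppose $\gamma\ge2$, and put $w=2\gamma-1$.*

(b) *If $M(i,j;m)$ is numerically equivalent to an effective divisor, then $i+wj\ge m$, with equality only if $j=0$.*

(c) *If $\rho<w$, then $M(r,1;r+\rho)$ is ample for $r\gg0$.*

*Proof.* (a) The class is a nef class plus a nonnegative multiple of $\Delta$. Its degree on $\Delta$ is $(2\gamma-2)m\ge0$.

(b) The degree on a fibre of the first projection is $i+wj-m$, so this number is nonnegative. If it is zero, the effective divisor is a sum of such fibres, hence numerically a multiple of $K_1$. The classes $K_1,K_2,\Delta$ are numerically independent, since the intersection matrix of the two fibres and $\Delta$ has determinant $2\gamma$. So $j=0$.

(c) The class is $rK_1+\bigl(K_2+(1-\rho)\Delta\bigr)$. The second summand has degree $w-\rho>0$ on the fibres of the first projection, so it is relatively ample. The class $K_1$ is pulled back from an ample class on the base. ∎

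## 3. Proof of Theorem A

Let $h\ge2$ be the smallest positive index with $b_h>0$, and scale $B$ so that $b_h=1$. Then $b_1=b_{h-1}=0$. Fix pairwise non-isomorphic smooth curves $C_0,C_1,C_2$ of genera
$$g_0=g-h\ge2,\qquad g_1=h-1,\qquad g_2=1,$$
and put $w=2g_0-1$. Note that $g_1,g_2<h\le g_0$.

Let $x$ be the stable curve obtained by attaching $(C_1,x_1)$ and $(C_2,x_2)$ to $C_0$ at distinct points $p_1,p_2$. It does not lie in the support of $B$. Its universal deformation ring is $k[[u]][[t_1,t_2]]$, where $t_i$ smooths the node $p_i$ and $u$ denotes the other parameters. For real $c>0$, define a valuation on this ring by
$$v_c\Bigl(\sum\phi_{ij}(u)\,t_1^it_2^j\Bigr)=\min\{i+cj:\phi_{ij}\ne0\}.$$
We apply $v_c$ to sections of line bundles by trivializing at $x$.

We will show that finite generation forces $v_c\ge m$ on all sections of degree $m$, for some $c<w$. We will then construct a section violating this bound.

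### 3.1. A constraint on all sections

**Proposition 2.** *Let $\ell$ and $m\ge1$ be integers, and let $s\in H^0(\mathcal X,\ell\lambda-m\delta_h)$. Every monomial $t_1^it_2^j$ occurring in $s$ at $x$ satisfies*
$$(i,j)=(m,0)\quad\text{or}\quad i+wj\ge m+1 .$$
*Consequently, if $m\le m_0$ and $c=wm_0/(m_0+1)$, then $v_c(s)\ge m$.*

*Proof.* Let $\mathcal U$ be the fibre square of the universal curve over $\mathcal M_{g_0}$, viewed as an open substack of $\overline{\mathcal M}_{g_0,2}$. Consider the clutching map
$$\xi:\mathcal Z=\mathcal U\times\mathcal M_{g_1,1}\times\mathcal M_{g_2,1}\longrightarrow\mathcal X .$$
The stack $\mathcal Z$ is smooth. Étale locally, $\xi$ is the inclusion of $\{t_1=t_2=0\}$, where $t_1,t_2$ smooth the two clutching nodes. These parameters are unique up to units. Hence
$$\mathcal I^d=(t_1^it_2^j:\ i+wj\ge d)$$
is a well-defined ideal of the étale sheaf $\xi^{-1}\mathcal O_{\mathcal X}$. If $N_1,N_2$ are the conormal line bundles of the two branches, then
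$$\mathcal I^d/\mathcal I^{d+1}=\bigoplus_{i+wj=d}N_1^{i}\otimes N_2^{j}.$$

Put $\mathcal L=\mathcal O(\ell\lambda-m\delta_h)$. If $s$ is a section of $\mathcal I^{m+1}\xi^{-1}\mathcal L$, the first assertion holds. Otherwise, let $d\le m$ be maximal such that $s$ is a section of $\mathcal I^d\xi^{-1}\mathcal L$. Its initial form has components
$$s_{ij}\in H^0(\mathcal Z,\xi^*\mathcal L\otimes N_1^i\otimes N_2^j),\qquad i+wj=d,$$
not all zero.

The stack $\mathcal Z$ is covered by surfaces $C\times C$, with $C$ of genus $g_0$ and the two pointed tails fixed. On such a surface $\lambda\equiv0$ and $N_i=\psi_i$. Also $\delta_h=\Delta$, because $g_1,g_2<h\le g/2$ implies that neither clutching node contributes to $\delta_h$.

A nonzero $s_{ij}$ is nonzero on one of these surfaces, so $M(i,j;m)$ is numerically effective there. Lemma 1(b) gives $d=m$ and $j=0$. Thus $s\in(t_1^m)+\mathcal I^{m+1}$ at $x$, which is the first assertion.

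For the second, if $i+wj\ge m+1$, then
$$i+cj\ \ge\ \frac{m_0}{m_0+1}(i+wj)\ \ge\ \frac{m_0(m+1)}{m_0+1}\ \ge\ m. \qquad ∎$$

### 3.2. Localizing at a Torelli fibre

Let $F\subset X$ be the set of curves of compact type whose components of positive genus are $C_0,C_1,C_2$. Such a curve is either a chain of these three curves, or a rational curve with all three attached.

For $\{i,j,l\}=\{0,1,2\}$, attaching $C_j$ and $C_l$ to $C_i$ gives a family of stable curves over
$$P_i=(C_i\times C_i)\times C_j\times C_l .$$
The images of $P_0,P_1,P_2$ cover $F$, and each contains the curves with a rational component. So $F$ is connected, and $F=f^{-1}(y)$ for $y=f(x)$.

Each node of a curve in $F$ separates exactly one $C_i$ from the other two. We then say that it has *type $i$*. A curve in $F$ has at most one node of each type.

Let $T$ be the spectrum of the henselization of $\mathcal O_{Y,y}$. Put $\mathcal X_T=\mathcal X\times_YT$, with coarse space $X_T=X\times_YT$. All closed points of $X_T$ lie in $F$. The universal deformation of $x$ maps to $\mathcal X_T$, so $v_c$ is defined on functions on $\mathcal X_T$.

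**Lemma 3.** *The boundary of $\mathcal X_T$ is a sum $D_0+D_1+D_2$ of effective Cartier divisors with the following property. At a curve of $F$ with a node of type $i$, the smoothing parameter of that node cuts out $D_i$; the other curves of $F$ do not lie on $D_i$. Moreover, $B$ pulls back to $D_0$.*

*Proof.* Let $\nu:\mathcal N\to\mathcal X$ be the relative singular locus of the universal curve. It is finite, and étale locally it is the disjoint union of the branches of the boundary.

The part of $\mathcal N$ over $F$ is the disjoint union of three subsets, according to the type of the node. These subsets are closed. Indeed, in the family over $P_i$, the nodes of types $j$ and $l$ form two sections, and those of type $i$ form a section over the diagonal.

Since $\mathcal N_T$ is proper over the henselian local scheme $T$, this decomposition of its closed fibre extends to a decomposition $\mathcal N_T=\mathcal N_0\sqcup\mathcal N_1\sqcup\mathcal N_2$. Put $D_i=\nu_*\mathcal N_i$.

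Nodes of types $0,1,2$ contribute to $\delta_h,\delta_{h-1},\delta_1$ respectively. The last assertion follows from $b_h=1$ and $b_{h-1}=b_1=0$. ∎

When $h=2$, the divisors $D_1$ and $D_2$ are two branches of the irreducible divisor $\Delta_1$. The localization lets us give them different coefficients. The next lemma takes us back to global sections.

**Lemma 4.** *Let $m\ge1$ be such that $mB$ is Cartier on $X$. There is a number $a(m)$ with the following property. For every $c>0$ and every function $\phi\in H^0(\mathcal X_T,\mathcal O(-mD_0))$, some section*
$$s\in H^0\bigl(X,\,m(a(m)\lambda-B)\bigr)$$
*satisfies $v_c(s)\le v_c(\phi)$.*

*Proof.* Choose $a(m)$ so that $ma(m)\lambda$ is Cartier on $Y$ and $f_*\mathcal O_X(-mB)\otimes\mathcal O_Y(ma(m)\lambda)$ is globally generated. Trivialize the second factor at $y$. By flat base change, $\phi=\sum\alpha_\mu s_\mu$, with $\alpha_\mu\in\mathcal O(T)$ and $s_\mu$ global sections. Since $v_c(\alpha_\mu)\ge0$, some $s_\mu$ has $v_c(s_\mu)\le v_c(\phi)$. ∎

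### 3.3. A function that violates the bound

**Proposition 5.** *For every $0<c<w$, there exist $m\ge1$ and $\phi\in H^0(\mathcal X_T,\mathcal O(-mD_0))$ with $v_c(\phi)<m$.*

*Proof.* Write $L(e_0,e_1,e_2)=-\sum e_iD_i$. The conormal bundle of a boundary branch is the product of the two cotangent lines at the node. So the pullback of this class to $P_i$ is the exterior sum
$$M(e_j,e_l;e_i)+e_jK_{C_j}+e_lK_{C_l}.$$

Choose a rational $\rho$ with $\max(c,1)<\rho<w$. For large $r$, the class $L(r+\rho,r,1)$ is nef on $P_0$ by Lemma 1(c). It is nef on $P_1$ and $P_2$ by Lemma 1(a), because its first coefficient is the largest. Hence it is nef on $F$.

On $F$ we have $L(1,1,1)\equiv\kappa$, which is ample. Therefore $L(e_0,e_1,e_2)$ is ample on $F$ for
$$(e_0,e_1,e_2)=(r+\rho+\varepsilon,\ r+\varepsilon,\ 1+\varepsilon)$$
and any rational $\varepsilon>0$. Take $\varepsilon$ so small that $c(1+\varepsilon)<\rho$. Then $e_1+ce_2<e_0$.

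A line bundle that is ample on the closed fibre of the proper morphism $X_T\to T$ is ample on $X_T$. After multiplying the $e_i$ by a suitable integer, the ideal $\mathcal O(-\sum e_iD_i)$ is therefore generated by global sections. Let $\phi$ be a section generating it at $x$.

At $x$, the function $\phi$ is a unit times $t_1^{e_1}t_2^{e_2}$. So $v_c(\phi)=e_1+ce_2<e_0$, and we take $m=e_0$. ∎

### 3.4. A function independent of $c$

The degree $m$ in Proposition 5 depends on $c$, and so does $a(m)$. To treat a fixed divisor $a\lambda-B$, we need one more function. Over $\mathbb C$, it is a product of linear forms in off-diagonal entries of the period matrix.

**Proposition 6.** *There exist $m\ge1$ and $\phi\in H^0(\mathcal X_T,\mathcal O(-mD_0))$ with $v_c(\phi)\le m$ for all $c>0$.*

*Proof.* Let $J=J_0\times J_1\times J_2$ be the Jacobian of $x$, and let $G$ be its finite group of polarized automorphisms. Let $\mathcal O$ be the strictly henselian local ring of the stack $\mathcal A_g$ at $J$. The ring $\mathcal O^G$ is the henselian local ring of the coarse space, so its elements pull back to functions on $\mathcal X_T$.

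Let $e\in\operatorname{End}(J)$ be the projector onto $J_0$. The endomorphism scheme of an abelian scheme is unramified over the base. So the locus in $\operatorname{Spec}\mathcal O$ over which $e$ lifts is a closed subscheme; let $I$ be its ideal. Since $J_0$ is the only indecomposable factor of dimension $g_0$, the group $G$ commutes with $e$ and preserves $I$.

For $\eta\in I$, put
$$\phi=\prod_{\sigma\in G}\sigma\eta\in\mathcal O^G,\qquad m=|G|.$$
Along $D_0$, the Jacobian splits off a factor deforming $J_0$. Hence, at each point of $F\cap D_0$, the ideal $I$ maps into the ideal of $D_0$. It follows that $\phi\in H^0(\mathcal X_T,\mathcal O(-mD_0))$.

Next we define an arc $\zeta:\operatorname{Spec}k[[t]]\to\mathcal X$ through $x$. Take a smoothing $\mathcal C\to\operatorname{Spec}k[[t]]$ of $C_0\cup C_1$ with regular total space. Choose a section through $p_2$, and attach the constant curve $(C_2,x_2)$ along it. Then $\zeta^*t_2=0$ and $\zeta^*t_1\in(t)$.

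*Claim: $\zeta^*I\not\subset(t^2)$.*

Suppose otherwise. Then $e$ lifts to an endomorphism $\tilde e$ of $(\mathcal J\times J_2)_S$, where $\mathcal J=\operatorname{Pic}^0(\mathcal C)$ and $S=\operatorname{Spec}k[t]/(t^2)$.

The Abel–Jacobi map of the generic fibre, based at the chosen section, extends to a morphism $\alpha:\mathcal C\to\mathcal J$, because $\mathcal C$ is regular and $\mathcal J$ is an abelian scheme [BLR, §8.4]. On the special fibre, its $J_0$-component sends $p\in C_0$ to $\mathcal O_{C_0}(p-p_2)$, and sends all of $C_1$ to $\mathcal O_{C_0}(p_1-p_2)$. Thus
$$\beta=\tilde e\circ(\alpha,0):\ \mathcal C_S\longrightarrow(\mathcal J\times J_2)_S$$
embeds $C_0$ and contracts $C_1$ to a point.

Choose a function $z$ near that point whose pullback to $C_0$ has a simple zero at $p_1$. Restrict $\beta^*z$ to the subscheme $2C_1$ of $\mathcal C_S=2C_0+2C_1$. It vanishes on $C_1$, so it gives a global section of
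$$\mathcal O_{\mathcal C}(-C_1)|_{C_1}\cong\mathcal O_{\mathcal C}(C_0)|_{C_1}\cong\mathcal O_{C_1}(x_1).$$
This section is nonzero at $x_1$, because the zero of $\beta^*z$ on $C_0$ is simple. But $x_1$ is a base point of $\mathcal O_{C_1}(x_1)$, since $g_1\ge1$. This contradiction proves the claim.

By the claim, for each $\sigma\in G$ the condition $\zeta^*(\sigma\eta)\in(t^2)$ defines a proper $k$-subspace of $I$. Choose $\eta$ outside these finitely many subspaces. Then $\zeta^*\phi$ has order exactly $m$. Since $\zeta^*t_2=0$ and $\zeta^*t_1\in(t)$, some monomial $t_1^i$ with $i\le m$ occurs in $\phi$. Hence $v_c(\phi)\le m$ for all $c$. ∎

### 3.5. Conclusion

Replacing the functions in Propositions 5 and 6 by powers, we may assume in both that $mB$ is Cartier on $X$. Let $m_1$ be the degree from Proposition 6, and put $a_1=a(m_1)$. These numbers do not depend on $c$.

Let $a>a_1$ be rational, and put $L=a\lambda-B$. Suppose that the section ring of $L$ is generated in degrees $m\le m_0$, with $m_0\geq 1$. Put $c=wm_0/(m_0+1)<w$.

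The divisor $B-\delta_h$ is effective and misses $x$, so Proposition 2 applies to the generators. Since $v_c$ is a valuation, we obtain
$$v_c(s)\ge m\qquad\text{for all }s\in H^0(X,mL)\text{ and all sufficiently divisible }m. \tag{1}$$

On the other hand, Lemma 4 and Propositions 6 and 5 give sections
$$s_1\in H^0\bigl(X,m_1(a_1\lambda-B)\bigr),\qquad v_c(s_1)\le m_1,$$
$$s_2\in H^0\bigl(X,m_2(a_2\lambda-B)\bigr),\qquad v_c(s_2)<m_2,$$
for some $m_2$ and $a_2$. Choose a positive integer $N$ so large that
$$\ell=Nm_1(a-a_1)+m_2(a-a_2)>0 .$$
For $q$ sufficiently divisible, choose $s_3\in H^0(X,q\ell\lambda)$ not vanishing at $x$. Then $s=(s_1^Ns_2)^q\,s_3$ is a section of $mL$, with $m=q(Nm_1+m_2)$, and $v_c(s)<m$. This contradicts (1).

Finally, $L$ is big, because $\lambda$ is big and $a_1\lambda-B$ is effective. Theorem A is proved. ∎

**Corollary 7.** *Let $g\ge4$, in any characteristic. A normal $\mathbb Q$-factorial projective variety $X'$ is not a Mori dream space in either of the following cases.*

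(i) *There is a surjective morphism $X'\to\overline M_g$.*

(ii) *There is a birational contraction $\overline M_g\dashrightarrow X'$ that contracts only boundary divisors and leaves some $\Delta_h$ with $h\ge2$ uncontracted.*

Case (i) includes $\overline M_{g,1}$ in positive characteristic, where Keel's divisor is semiample. Case (ii) includes the moduli space of pseudostable curves.

*Proof.* Case (i) follows from [Ok]. For (ii), the complement of $M_g$ in the normal variety $Y$ has codimension at least two. So sections of multiples of $\lambda$ on $M_g$ extend to $X$. Allowing poles along the contracted boundary divisors therefore creates no new sections, and $a\lambda-\delta_h$ has the same section ring as its pushforward to $X'$. ∎

## 4. Proof of Theorem B

Put $\gamma=g-1\ge10$, and let $C$ be a very general complex curve of genus $\gamma$. Let $f_1,f_2$ be the fibre classes on $C\times C$. Ciliberto and Kouvidakis [CK] (see also [Ro]) proved that Nagata's conjecture implies that
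$$\Lambda=(1+\sqrt\gamma)(f_1+f_2)-\Delta$$
is nef. By [OA], it is therefore nef. Direct computation gives $\Lambda^2=0$ and $\Lambda\cdot\Delta=2(\gamma+\sqrt\gamma)>0$.

Gluing the two marked points gives a map $\theta:C\times C\to\mathcal X$. It satisfies $\theta^*\lambda\equiv0$, $\theta^*\delta_0=-\psi_1-\psi_2$, $\theta^*\delta_1=\Delta$, and $\theta^*\delta_i=0$ for $i\ge2$. For $L=a\lambda-\sum b_i\delta_i$ we get
$$\theta^*L\equiv M(b_0,b_0;b_1)\equiv2(\sqrt\gamma-1)\,b_0\,\Lambda+(2\sqrt\gamma\,b_0-b_1)\,\Delta. \tag{2}$$

*The inequalities are necessary.* Suppose $L$ is represented by an effective divisor containing no boundary component. The surfaces $\theta(C\times C)$ sweep out a dense subset of $\Delta_0$, so $\theta^*L$ is effective for very general $C$. Intersecting (2) with $\Lambda$ gives $b_1\le2\sqrt\gamma\,b_0$.

For $i\ge1$, moving the node along the component of genus $g-i$ gives curves sweeping out a dense subset of $\Delta_i$. The degree of $L$ on them is $(2(g-i)-2)b_i$. So $b_i\ge0$ for $i\ge1$, and then also $b_0\ge0$.

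*The inequalities are sufficient.* Let $B=\sum b_i\delta_i$ have positive rational coefficients, with $b_1<2\sqrt\gamma\,b_0$. We show that $a\lambda-B$ is movable for $a\gg0$. First we find, for each $i$, a fibre $F_i$ of $f$ that meets $\Delta_i$ and on which $-B$ is ample.

For $i\ge1$, take the fibre through a curve with two smooth components of genera $i$ and $g-i$. It meets no other boundary divisor, so $-B\equiv b_i\kappa$ on it.

For $i=0$, take $F_0=\theta(C\times C)$. This is a whole fibre. Indeed, a stable curve of genus $g$ whose normalization has Jacobian $J(C)$ is either $C$ with two points identified, or $C$ with a nodal rational tail.

The class $M(b_0,b_0;b_1)$ is nef for $b_1=0$ by Lemma 1(a), and for $b_1=2\sqrt\gamma\,b_0$ by (2). Hence it is nef on the whole cone $0\le b_1\le2\sqrt\gamma\,b_0$. Our pair $(b_0,b_1)$ is in the interior of this cone. So $-B-\varepsilon\kappa$ is nef on $F_0$ for small $\varepsilon>0$, and $-B$ is ample on $F_0$.

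Ampleness on a fibre implies relative ampleness near it. Thus, for suitable $m$, the map $f^*f_*\mathcal O(-mB)\to\mathcal O(-mB)$ is surjective along all the $F_i$. It is also surjective on $M_g$, where $f$ is an isomorphism.

For suitable large $a$, the sheaf $f_*\mathcal O(-mB)\otimes\mathcal O(ma\lambda)$ is globally generated. The base locus of $|m(a\lambda-B)|$ then lies in the boundary and contains no $\Delta_i$. So $a\lambda-B$ is movable.

This proves the first assertion. The image of a rational polyhedral cone under a rational linear map is closed and rational polyhedral, which gives the second. ∎

## 5. Genus three

In this section $k=\mathbb C$ and $X=\overline M_3$. Corollary C follows from Theorem A and the next statement.

**Proposition 8.** *The Cox ring of $\overline M_3$ is finitely generated.*

Put
$$\begin{aligned}
H&=9\lambda-\delta_0-3\delta_1,& A&=12\lambda-\delta_0,& P&=10\lambda-\delta_0-2\delta_1,\\
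Q&=28\lambda-3\delta_0-8\delta_1,& R&=21\lambda-2\delta_0-6\delta_1 .
\end{aligned}$$
Here $H$ is the class of the hyperelliptic divisor [HM], which we also call $H$. We have
$$4P=A+Q,\qquad 4R=12\lambda+8H=3Q+\delta_0. \tag{3}$$

We use the following results.

- The classes $\lambda,A,P$ are semiample [Ru, Prop. 3.3.6].
- Let $Z$ be the GIT quotient of plane quartics. Let $\Xi\subset X$ be the closure of the four-dimensional locus of two elliptic curves meeting at two points. By [HL, Theorems 1–2 and §2], the birational map $\varphi:X\dashrightarrow Z$ is regular off $\Xi$, and the part of its graph over $\Xi$ maps into a curve of $Z$ (the tacnodal locus). The map $\varphi$ sends $H$ to the double conic and $\Delta_0$ to the discriminant divisor. On a general point of $\Delta_1$, it replaces the elliptic tail by a cusp.

*Proof.* **Two small modifications.** Let $f':X\to Y'$ be the contraction defined by $\lambda+P$. Let $W^-$ and $W$ be the normalizations of the closures of the images of $X$ in $Y'\times Z$ and $Y\times Z$. There is a birational morphism $W^-\to W$.

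Moving an attaching point along an elliptic component gives curves sweeping out $\Xi$, with degrees $(\lambda,\delta_0,\delta_1)=(0,-2,1)$. They are contracted by $f'$, so $\dim f'(\Xi)\le3$. The part of the graph of $\varphi$ over $\Xi$ thus has image of dimension at most $4$ in $Y'\times Z$. Hence every prime divisor of the sixfolds $W^-$ and $W$ comes from $X$.

Conversely, no divisor of $X$ is contracted on $W$. Divisors meeting $M_3$ survive on $Y$, and $\Delta_0$ survives on $Z$. At a general point of $\Delta_1$, the space $Z$ remembers the pointed genus two curve and $Y$ remembers the elliptic curve. So $W$ and $W^-$ are isomorphic to $X$ in codimension one.

A general pencil of elliptic tails has degrees $(1,12,-1)$. A general pencil of curves of type $(2,4)$ on $\mathbb P^1\times\mathbb P^1$ has degrees $(3,28,0)$. Both pencils avoid $\Xi$ and are contracted by $\varphi$. So an ample class on $Z$ pulls back to a positive multiple of $Q$. Thus $\lambda,P,Q$ are semiample on $W^-$, and $\lambda,Q$ are semiample on $W$.

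**A third small modification.** On $W$, the set $H\cap\Delta_0$ maps finitely into $f(\Delta_0)\times\{\text{double conic}\}$, so it has dimension at most $3$. By (3), a multiple of the Weil divisor $8H-\delta_0$ is the divisor of a rational section of a line bundle $\mathcal L$ on $W$. Let $W^+$ be the normalized closure of the graph of this section in $\mathbb P(\mathcal O\oplus\mathcal L)$.

The map $W^+\to W$ is an isomorphism off $H\cap\Delta_0$, and its fibres have dimension at most one. So it is small. On $W^+$, the divisors $H$ and $\Delta_0$ lie over the zero and infinity sections, and are therefore disjoint.

The two expressions for $4R$ in (3) now show that a multiple of $R$ is base point free on $W^+$. So $\lambda,Q,R$ are semiample on $W^+$. They span its rational class group, so $W^+$ is $\mathbb Q$-factorial.

**The three cones suffice.** Let $E$ be a prime divisor other than $\Delta_0,\Delta_1,H$, with class
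$$a\lambda-b_0\delta_0-b_1\delta_1=c_1\lambda+c_2Q+c_3R .$$
Pencils of elliptic tails, and curves obtained by moving the node, both sweep out $\Delta_1$. They give $a-12b_0+b_1\ge0$ and $b_1\ge0$.

Take a curve in $H\subset W^+$ not contained in $E$. On it $Q$ and $R$ have degree zero, so $\lambda$ has positive degree. This gives $2a-7b_1=2c_1\ge0$.

Take a curve in $\Delta_0\subset W^+$ that is contracted in $Y$ and not contained in $E$. On it $\lambda$ and $R$ have degree zero, so $Q$ has positive degree. This gives $3b_0-b_1=c_2\ge0$.

These four inequalities define the cone spanned by $\lambda,A,Q,R$. By (3), this cone is
$$\langle\lambda,A,P\rangle\ \cup\ \langle\lambda,P,Q\rangle\ \cup\ \langle\lambda,Q,R\rangle .$$
The three pieces are spanned by semiample classes on $X$, $W^-$ and $W^+$ respectively. The corresponding subalgebras of the Cox ring are therefore finitely generated [HK, Lemma 2.8].

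The Cox ring is generated by the equations of prime divisors. So it is generated by these three subalgebras and the equations of $\Delta_0$, $\Delta_1$ and $H$. ∎
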